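\documentclass{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title[Algebraic time decay under arbitrary trapping]{Algebraic time decay under arbitrary trapping: sharp bounds for scattered solutions of the wave equation}
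\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35B40, 35L05, 35P25}
\keywords{wave equation, local energy decay, trapping, time delay, Huygens' principle}

\begin{abstract}
This article shows that a wave which reaches a bounded obstacle in $\R^3$ from infinity leaves it at an algebraic rate, however strongly the obstacle traps. For every compact sound-soft obstacle, the local energy produced by an incident pulse of finite smoothness is integrable in time and bounded by $C/t$, where $C$ depends on the obstacle only through its size. The far field is also $O(1/t)$, and it is absolutely integrable. By comparison, the known rate for general smooth obstacles and general data is logarithmic. The exponent is exact, in the sense of a dichotomy: either the cut-off resolvent grows polynomially and all smooth pulses decay super-algebraically, or a generic smooth pulse violates every bound $O(t^{-1-\varepsilon})$. Sound-hard and penetrable scatterers are covered as well. For smooth obstacles we further prove that plane waves decay like $1/t$ with no loss of derivatives, in the mean over the direction of incidence, and that data supported anywhere outside the convex hull decay algebraically.
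\end{abstract}

\maketitle

\section{Introduction}

We consider a pulse that travels from infinity towards a bounded obstacle $\Omega\subset\R^3$, and we ask how fast the energy $E(u,t)$ of the total field $u$ in a fixed ball tends to zero. Anderson and Bruno~\cite{AB} proved that the decay is super-algebraic if $\Omega$ satisfies a ``$q$-growth condition'', which is a polynomial bound on a frequency-domain solution operator. Their motivation came in part from frequency-time hybrid solvers~\cite{ABL}, which must decide when the field generated by a given pulse can be discarded. But the $q$-growth condition has been verified only for particular geometries, and a single stable periodic ray can destroy it. In that situation the available rate has been the logarithmic one of Burq~\cite{Burq98}, which cannot be improved for general initial data.

This paper shows that logarithmic decay never occurs in the scattering problem. Let $f$ denote the plane-wave profile of the incident pulse, normalized so that $\|f\|_{L^2}^2$ is its energy. We prove that, for \emph{every} compact obstacle,
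\begin{equation}\label{intro}
\int_0^\infty E(u,t)\,dt+\sup_{t\ge0}\,(1+t)\,E(u,t)\le C\|f\|_{H^{3/2}}^2 .
\end{equation}
No assumption is made on the rays, on the resolvent, or on the regularity of the boundary. The constant depends only on the duration of the pulse and on the radius of a ball containing $\Omega$.

We also determine exactly when the exponent in~\eqref{intro} can be improved. If every smooth pulse decays like $t^{-1-\varepsilon}$ for some $\varepsilon>0$, then the resolvent is polynomially bounded and the decay is super-algebraic. Thus the decay exponent of an obstacle under smooth illumination from infinity is either $1$ or $\infty$. In particular, for Lipschitz obstacles the hypothesis of~\cite{AB} is necessary for any gain in the exponent.

A single resonant mode explains both results. A mode of lifetime $1/\gamma$ is coupled to the exterior with strength $\gamma$, so it captures a fraction $O(\gamma)$ of the energy of a pulse of fixed duration. It therefore contributes about $\gamma e^{-\gamma t}$ to $E(u,t)$. Whatever the value of $\gamma$, this quantity has integral $1$ and is at most $1/t$, and it is comparable to $1/t$ when $t=1/\gamma$. The proofs do not use resonances: they replace the sum over modes by a Hilbert--Schmidt norm, which the heat kernel controls uniformly in $\Omega$.

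\subsection{Overview}
Section~\ref{sec:prelim} describes the scatterers and incident fields under consideration. Section~\ref{sec:universal} proves~\eqref{intro}, together with bounds on the far field (Theorem~\ref{thm:main}) and on the Neumann trace (Corollary~\ref{cor:trace}). Section~\ref{sec:sharp} establishes the dichotomy (Theorem~\ref{thm:dich}). Section~\ref{sec:other} treats plane waves (Theorem~\ref{thm:plane}) and sources outside the convex hull of a smooth obstacle (Theorem~\ref{thm:near}), using an approximation lemma proved in the Appendix. We work in three dimensions throughout. Except in the loss-free case of Theorem~\ref{thm:plane}, the number of derivatives required of the data is not claimed to be optimal.

\subsection{Further background on decay estimates}
Local energy decays exponentially outside star-shaped and non-trapping obstacles~\cite{LP,Mor66,MRS,Mel}. Trapping rules out any uniform rate without loss of derivatives~\cite{Ral}. With such a loss, fast decay is known for certain unions of strictly convex bodies~\cite{Ika,Vac} and, more generally, under polynomial resolvent bounds~\cite{AB,BD,BP,CDY}. Bounds of this type hold for some cavities with parallel walls~\cite{CSGS}.

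For an arbitrary smooth obstacle, Burq~\cite{Burq98} proved that the cut-off resolvent grows at most exponentially, and that data with $s$ extra derivatives have local energy $O((\log t)^{-2s})$. Stable rays give rise to quasimodes~\cite{Pop,CP} which exclude every algebraic rate. These quasimodes are placed inside the trap at time zero, so they do not conflict with~\eqref{intro}. For general compact obstacles the resolvent can grow arbitrarily fast~\cite{CS1,CS2}.

In the frequency domain it is known that strong trapping is hard to observe. The resolvent is polynomially bounded outside a set of frequencies of small measure~\cite{LSW,CS2}. For smooth scatterers it also obeys the non-trapping bound when it is cut off far from the scatterer~\cite{Burq02,CV}. We are not aware of a previously published algebraic time-decay estimate, for data of finite smoothness, that allows for arbitrary trapping.

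Several of the ideas we combine are classical. The integral bound in~\eqref{intro} is a wave analogue of Kac's recurrence lemma~\cite{Kac}. It reflects the relation between dwell time and density of states that is familiar in physics~\cite{Smith,Pierrat}, and its proof uses the device of Rosenblum's lemma from trace-class scattering theory~\cite[\S XI.3]{RS}. The monotonicity that turns integral bounds into pointwise ones goes back to Morawetz~\cite{Mor66} and to Lax and Phillips~\cite{LP}; our Lemma~\ref{lem:boot} is an energy version of the bootstrap domain of dependence of~\cite{AB}. Finally, a $1/t$ law for survival probabilities, based on the single-mode heuristic above, was proposed and observed numerically for the open kicked rotator by Casati, Maspero and Shepelyansky~\cite{CMS}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Scatterers and local energy}
Let $B_r\subset\R^3$ denote the open ball of radius $r$ about the origin. Units are chosen so that the scatterer lies in $B_1$ and the exterior wave speed equals $1$.

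\begin{definition}[Scatterers]\label{def:scat}
A \emph{scatterer} consists of the following data.
\begin{enumerate}
\item A compact, possibly empty, set $\Omega\subset B_1$ with connected complement $\Omega^c$.
\item A real symmetric matrix function $a$ and a scalar function $m$, both measurable, such that $c_*^{-1}\le a,m\le c_*$, and such that $a=I$ and $m=1$ outside $B_1$.
\item A space $V$, equal to $H_0^1(\Omega^c)$ (sound-soft case) or, provided $\Omega^c$ is a Lipschitz domain, to $H^1(\Omega^c)$ (sound-hard case).
\end{enumerate}
It is called an \emph{obstacle} if $a\equiv I$ and $m\equiv1$. A \emph{smooth obstacle} is a sound-soft obstacle for which $\Omega^c$ is a $C^\infty$ domain.
\end{definition}

We study the equation $u_{tt}+Pu=0$, where $P=-m^{-1}\nabla\cdot a\nabla$ is the self-adjoint operator on $L^2=L^2(\Omega^c,m\,dx)$ with form domain $V$. The Sobolev inequality $\|v\|_{L^6}\le C_S\|\nabla v\|_{L^2}$ holds on $V$, with an absolute constant in the sound-soft case. It shows that $\ker P=0$. By~\cite[Thm.~2.4.2]{Davies} it also implies that
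\begin{equation}\label{heat}
\|e^{-tP}\|_{L^2\to L^\infty}\le C(c_*,C_S)\,t^{-3/4},\qquad t>0.
\end{equation}

We fix a radius $R\ge3$ and a duration $T>0$, and we set $t_0=T+3R$. A constant is called \emph{uniform} if it depends only on $R$, $T$, $c_*$ and $C_S$. For sound-soft obstacles, uniform constants are thus independent of $\Omega$. The local energy is
\[
E(u,t)=\int_{\Omega^c\cap B_R}\big(a\nabla u\cdot\overline{\nabla u}+m|u_t|^2\big)\,dx .
\]
Let $\cH$ be the completion of $V\times L^2$ in the corresponding global energy norm. Solutions are given by a unitary group $U(t)=e^{itH}$ on $\cH$, and $|H|$ acts as $\sqrt P$ on each component. We also use the restriction operator
\[
\Lambda:\cH\to\cY=L^2(\Omega^c\cap B_2;\mathbb C^4),\qquad \Lambda(w_0,w_1)=(a^{1/2}\nabla w_0,\,m^{1/2}w_1)|_{B_2},
\]
for which $\|\Lambda w\|^2$ is the energy of $w$ in $B_2$.

\subsection{Incident pulses and far fields}
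Let $\cN=L^2(S^2)$. For $f\in L^2(\R;\cN)$ we write
\[
\tau_tf=f(\cdot+t),\qquad \hat f(\omega)=\int f(s)e^{-i\omega s}ds,\qquad
\|f\|_\nu^2=\frac1{2\pi}\int\langle\omega\rangle^{2\nu}\|\hat f(\omega)\|^2d\omega,
\]
where $\langle\omega\rangle=(1+\omega^2)^{1/2}$. The same notation is used for scalar functions, and $\one_I(D)$ denotes multiplication of $\hat f$ by the indicator function of $I$. The superposition of plane waves
\begin{equation}\label{bdef}
b(x,t)=c_0\int_{S^2}f(t-x\cdot\theta,\theta)\,d\theta,\qquad c_0=(2\sqrt2\,\pi)^{-1},
\end{equation}
solves the free wave equation. By the translation representation of Lax and Phillips~\cite[Ch.~IV]{LP}, the map $Jf=(b,b_t)|_{t=0}$ extends to a unitary operator from $L^2(\R;\cN)$ onto the free energy space $\cH_0$, and the free group satisfies $U_0(t)J=J\tau_t$.

By~\eqref{bdef}, the elements of the mutually orthogonal spaces
\[
\cD_-=JL^2([R,\infty);\cN),\qquad \cD_+=JL^2((-\infty,-R];\cN)
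\]
vanish in $B_R$. These spaces may therefore be regarded as subspaces of $\cH$, and $U(t)=U_0(t)$ on $\cD_\pm$ for $\pm t\ge0$. Hence, for compactly supported $f$, the expressions
\[
\cW_-f=U(t)J\tau_{-t}f,\qquad \cW_+f=U(-t)J\tau_tf
\]
are independent of $t$ for large $t$. They extend to isometries $\cW_\pm:L^2(\R;\cN)\to\cH$, which agree with $J$ on $J^{-1}\cD_\pm$ and satisfy
\begin{equation}\label{intertw}
U(t)\cW_\pm=\cW_\pm\tau_t,\qquad \one_I(H)\cW_\pm=\cW_\pm\one_I(D).
\end{equation}
The time reversal $\cT(w_0,w_1)=(w_0,-w_1)$ exchanges $\cD_+$ and $\cD_-$. Writing $\check f(s,\theta)=f(-s,-\theta)$, we have
\begin{equation}\label{reversal}
\cT U(t)=U(-t)\cT,\qquad \cT\cW_-f=\cW_+\check f .
\end{equation}

\begin{definition}[Pulses]
A \emph{pulse} is a function $f\in L^2(\R;\cN)$ supported in $[0,T]$. Its \emph{total field} is the solution $u$ with $(u,u_t)=U(t)\cW_-f$. Its \emph{far field} is $g=\cW_+^*\cW_-f\in L^2(\R;\cN)$.
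\end{definition}

Thus $u$ coincides with the incident field~\eqref{bdef} until the latter reaches the scatterer. Up to a constant factor, $g(s,\theta)$ is the limit of $r\,u_t(r\theta,s+r)$ as $r\to\infty$~\cite[Ch.~IV]{LP}.

\subsection{The remaining energy and a bootstrap estimate}
Let $\Pi$ be the orthogonal projection of $\cH$ onto $\cK=(\cD_+\oplus\cD_-)^\perp$, and define
\[
Z(t)=\Pi U(t)|_{\cK}\quad(t\ge0),\qquad e_w(t)=\|\Pi U(t)w\|^2 .
\]
Since $w=\Pi w$ in $B_R$, the energy of $U(t)w$ in $B_R$ is at most $e_w(t)$. For a pulse we abbreviate $e_{\cW_-f}$ to $e_f$. Note that $U(t)\cW_-f\perp\cD_-$ for $t\ge T$, by~\eqref{intertw}.

\begin{lemma}\label{lem:boot}
Let $w\perp\cD_-$. For $t\ge0$ we have $U(t)w\perp\cD_-$ and $\Pi U(t)w=Z(t)\Pi w$, and the function $e_w(t)=\dist(U(t)w,\cD_+)^2$ is non-increasing. For $t\ge2R$ we have, with uniform constants,
\begin{gather}
e_w(t)\le\|\Lambda U(t)w\|^2+C\int_{t-2R}^t\|\Lambda U(s)w\|^2ds,\label{boot1}\\
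(t-2R)\,e_w(t)\le\int_{2R}^te_w(s)\,ds\le C\int_0^t\|\Lambda U(s)w\|^2ds.\label{boot2}
\end{gather}
\end{lemma}

\begin{proof}
The first assertions hold because $U(t)$, for $t\ge0$, preserves both $\cD_+$ and $\cD_-^\perp=\cK\oplus\cD_+$.

Let $u$ be the solution with data $w$, and let $S=\{1<|x|<2\}$. Choose $\chi\in C_c^\infty(B_2)$ equal to $1$ near $\overline{B_1}$, and $\eta\in C_c^\infty(S)$ with integral $1$. Put $\mu(t)=\int\eta u\,dx$ and $\tilde u=\chi\mu+(1-\chi)u$. This function is defined on all of $\R^3$, and
\[
(\partial_t^2-\Delta)\tilde u=F:=\chi\mu''+2\nabla\chi\cdot\nabla u+(u-\mu)\Delta\chi .
\]
Since $\mu''=-\int\nabla\eta\cdot\nabla u\,dx$, the Poincar\'e inequality on $S$ gives $\|F(s)\|_{L^2}\le C\|\Lambda U(s)w\|$.

The data $\tilde w(s)=(\tilde u,\tilde u_t)(s)$ agree with $U(s)w$ outside $B_2$. For $s\ge0$ they are therefore orthogonal to $\cD_-$ in $\cH_0$, which means that $J^{-1}\tilde w(s)$ is supported in $(-\infty,R]$. Hence $d=U_0(2R)\tilde w(t-2R)$ belongs to $\cD_+$. In $B_2$ the difference $U(t)w-d$ equals $U(t)w$. Outside $B_2$ it equals $\tilde w(t)-d$, whose norm is at most $\int_{t-2R}^t\|F(s)\|\,ds$ by Duhamel's formula. This proves~\eqref{boot1}. Integration and monotonicity then yield~\eqref{boot2}.
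\end{proof}

In particular $Z(t)$ is a contraction semigroup, the Lax--Phillips semigroup. We denote its generator by $\cA$. Taking Laplace transforms we see that, for $\operatorname{Re}z>0$, the operator $(z-iH)^{-1}$ preserves $\cD_-^\perp$, and
\begin{equation}\label{compress}
\Pi(z-iH)^{-1}=(z-\cA)^{-1}\Pi\quad\text{on }\cD_-^\perp .
\end{equation}

\section{Algebraic decay of local energies and far fields for arbitrary scatterers}\label{sec:universal}

This section establishes the main decay estimates. From here on, a statement involving the exponent $\sigma$ is asserted in two versions:
\begin{itemize}
\item with $\sigma=3/2$ and a uniform constant, for every scatterer;
\item with $\sigma=1$ and a constant that may also depend on $\Omega$, for every smooth obstacle.
\end{itemize}

\begin{theorem}\label{thm:main}
For every scatterer and every pulse with $\|f\|_\sigma<\infty$, the total field satisfies
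\begin{equation}\label{mainE}
\int_0^\infty E(u,t)\,dt+\sup_{t\ge0}\,(1+t)E(u,t)\le C\|f\|_\sigma^2,
\end{equation}
and $tE(u,t)\to0$ as $t\to\infty$. If $\|f\|_5<\infty$, the far field satisfies, with a uniform constant,
\begin{equation}\label{maing}
\int_0^\infty\|g(t)\|_{\cN}\,dt+\sup_{t\ge0}\,(1+t)\|g(t)\|_{\cN}\le C\|f\|_5 .
\end{equation}
\end{theorem}

The quantity estimated in~\cite{AB} is the Neumann trace of the total field. It, too, decays algebraically without any growth condition.

\begin{corollary}[Decay of the boundary density]\label{cor:trace}
For a sound-soft obstacle with Lipschitz boundary $\Gamma$, the density $\psi=\partial_{\mathbf n}u|_\Gamma$ satisfies
\[
\int_0^\infty\|\psi(t)\|_{L^2(\Gamma)}^2dt+\sup_{t\ge0}\,(1+t)\|\psi(t)\|_{L^2(\Gamma)}^2\le C(\Gamma,T)\,\|f\|_{5/2}^2 .
\]
\end{corollary}

\begin{proof}
On a bounded Lipschitz domain, a function $v\in H_0^1$ with $\Delta v\in L^2$ satisfies $\|\partial_{\mathbf n}v\|_{L^2}\le C(\|v\|_{H^1}+\|\Delta v\|_{L^2})$~\cite[Thm.~4.24]{McLean}. Apply this on $\Omega^c\cap B_2$ to $v=\chi u(t)$, with $\chi$ as in the proof of Lemma~\ref{lem:boot}. Since $\Delta u=u_{tt}$ and $u=0$ on $\Gamma$, the Poincar\'e inequality gives $\|\psi(t)\|^2\le C(E(u,t)+E(u_t,t))$. Now use~\eqref{mainE} for the pulses $f$ and $f'$.
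\end{proof}

The proof of Theorem~\ref{thm:main} is given at the end of the section, after three lemmas. The first counts the states of a given frequency that can be located near the scatterer.

\begin{lemma}\label{lem:count}
Let $Q_I=\one_{B_3}\one_I(\sqrt P)$. If $\lambda>0$ and $I\subset[\lambda,2\lambda]$ is an interval, then
\begin{equation}\label{cacc}
\|\Lambda\one_I(|H|)\|^2\le C(1+\lambda^{-2})\|Q_I\|^2
\end{equation}
with a uniform constant, both in the operator norm and in the Hilbert--Schmidt norm. Moreover,
\begin{equation}\label{count}
\|\Lambda\one_{[k,k+1]}(|H|)\|_{\HS}^2\le C\langle k\rangle^{2\sigma},\qquad k\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta\in C_c^\infty(B_3)$ be real and equal to $1$ on $B_2$. Pairing $Pv$ with $\zeta^2v$, for $v$ in the domain of $P$, gives
\[
\int_{\Omega^c\cap B_2}a\nabla v\cdot\overline{\nabla v}\,dx\le C(1+\lambda^2)\|\one_{B_3}v\|^2+C\lambda^{-2}\|\one_{B_3}Pv\|^2 .
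\]
The range of $\one_I(|H|)$ consists of the vectors $w=(P^{-1/2}v_0,v_1)$ with $v_0,v_1\in\Ran\one_I(\sqrt P)$, and $\|w\|^2=\|v_0\|^2+\|v_1\|^2$. For such a vector,
\[
\|\Lambda w\|^2\le C(1+\lambda^2)\|Q_IP^{-1/2}v_0\|^2+C\lambda^{-2}\|Q_IP^{1/2}v_0\|^2+\|Q_Iv_1\|^2 .
\]
Since $\lambda\le\sqrt P\le2\lambda$ on $\Ran\one_I(\sqrt P)$, both versions of~\eqref{cacc} follow.

An operator from $L^2$ to $L^\infty$, restricted to a set of finite measure, is Hilbert--Schmidt. Thus~\eqref{heat} yields, for all $\lambda>0$,
\[
\|Q_{[0,\lambda]}\|_{\HS}^2\le e^2\|\one_{B_3}e^{-P/\lambda^2}\|_{\HS}^2\le C\|e^{-P/\lambda^2}\|_{L^2\to L^\infty}^2\le C\lambda^3 .
\]
Together with~\eqref{cacc}, this proves~\eqref{count} with $\sigma=3/2$ for $k\ge1$. For $k\le1$ we sum~\eqref{cacc} over the intervals $[2^{-j},2^{1-j}]$, $j\ge0$, and use $\ker P=0$.

For a smooth obstacle it remains to show that $\|Q_{[k,k+1]}\|_{\HS}^2\le Ck^2$ for $k\ge1$. Let $\varphi\ge0$ be an even Schwartz function with $\varphi\ge1$ on $[-1,1]$ and $\supp\hat\varphi\subset[-1,1]$. Put $\varphi_k(\lambda)=\varphi(\lambda-k)+\varphi(\lambda+k)$. Then $\varphi_k(\sqrt P)$ is a superposition of the operators $\cos(t\sqrt P)$ with $|t|\le1$. By finite speed of propagation, $\varphi_k(\sqrt P)\one_{B_3}$ does not change if $P$ is replaced by the Dirichlet Laplacian of the smooth bounded domain $\Omega^c\cap B_5$. Denoting the eigenvalues of the latter by $\lambda_j^2$, we obtain
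\[
\|Q_{[k,k+1]}\|_{\HS}^2\le\|\varphi_k(\sqrt P)\one_{B_3}\|_{\HS}^2\le\sum_j\varphi_k(\lambda_j)^2 .
\]
By Seeley's theorem~\cite{Seeley}, $\#\{j:\lambda_j\le\lambda\}=c\lambda^3+O(\lambda^2)$. Each interval $[\lambda,\lambda+1]$ therefore contains $O(\langle\lambda\rangle^2)$ of the $\lambda_j$, and the last sum is $O(k^2)$.
\end{proof}

\begin{lemma}\label{lem:kernel}
There are Hilbert--Schmidt operators $W_\pm(\omega):\cN\to\cY$, defined for almost every $\omega\in\R$, such that
\begin{equation}\label{Wrep}
\Lambda U(t)\cW_\pm f=\frac1{2\pi}\int e^{i\omega t}W_\pm(\omega)\hat f(\omega)\,d\omega
\end{equation}
whenever $\hat f$ has compact support, and
\begin{equation}\label{WL2}
\int_n^{n+1}\|W_\pm(\omega)\|_{\HS}^2\,d\omega\le C\langle n\rangle^{2\sigma},\qquad n\in\mathbb Z .
\end{equation}
For every $f\in L^2(\R;\cN)$,
\begin{equation}\label{Planch}
\int_\R\|\Lambda U(t)\cW_\pm f\|^2dt\le\int\|W_\pm\hat f\|^2d\omega,\qquad
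\sup_t\|\Lambda U(t)\cW_\pm f\|\le\int\|W_\pm\hat f\|\,d\omega .
\end{equation}
\end{lemma}

\begin{proof}
Let $I=[n,n+1]$. By~\eqref{intertw} and~\eqref{count}, the operator $\Lambda\cW_\pm\one_I(D)=\Lambda\one_I(H)\cW_\pm$ has squared Hilbert--Schmidt norm at most $C\langle n\rangle^{2\sigma}$. As an operator acting on $\hat f\in L^2(I\times S^2)$, it therefore has a square-integrable kernel. This kernel defines $W_\pm$ on $I$, and it gives~\eqref{WL2} as well as~\eqref{Wrep} at $t=0$. Replacing $f$ by $\tau_tf$ gives~\eqref{Wrep} for all $t$.

For compactly supported $\hat f$, the bounds~\eqref{Planch} follow from~\eqref{Wrep} and Plancherel's theorem. The general case follows by truncating $\hat f$ and using Fatou's lemma.
\end{proof}

Under strong trapping $W_\pm(\omega)$ is very large near certain frequencies. The point of~\eqref{WL2} is that its mean square is unaffected by these peaks.

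For the next lemma, let $\{h_j\}$ be an orthonormal basis of $\cN$. For a scalar function $\phi$ supported in $[0,T]$ we define
\[
e^\Sigma_\phi(t)=\sum_je_{\phi\otimes h_j}(t).
\]
Being a squared Hilbert--Schmidt norm, this quantity does not depend on the basis.

\begin{lemma}\label{lem:kac}
For every pulse $f$ we have
\[
\int_{t_0}^\infty e_f(t)\,dt+\sup_{t\ge2t_0}t\,e_f(t)\le C\|f\|_\sigma^2 .
\]
The same bound holds with $e_f$ and $f$ replaced by $e_\phi^\Sigma$ and $\phi$.
\end{lemma}

\begin{proof}
Apply~\eqref{boot2} to $w=U(T)\cW_-f$, and then use~\eqref{Planch} and~\eqref{WL2}. The result is
\[
\int_{t_0}^\infty e_f\,dt\le C\int\|W_-\hat f\|^2d\omega\le C\sum_{n\in\mathbb Z}\langle n\rangle^{2\sigma}\sup_{[n,n+1]}\|\hat f\|^2 .
\]
We have $\sup_{[n,n+1]}\|\hat f\|^2\le2\int_n^{n+1}(\|\hat f\|^2+\|\partial_\omega\hat f\|^2)\,d\omega$. The last sum is therefore at most $C(\|f\|_\sigma^2+\|sf\|_\sigma^2)$, and this is at most $C\|f\|_\sigma^2$ because $f$ is supported in $[0,T]$. The pointwise bound follows since $e_f$ is non-increasing on $[T,\infty)$. The proof for $e_\phi^\Sigma$ is identical, in view of the identity $\sum_j\|W_-\hat\phi\,h_j\|^2=\|W_-\|_{\HS}^2|\hat\phi|^2$.
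\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $E(u,t)\le e_f(t)\le\|f\|_0^2$ for all $t$, Lemma~\ref{lem:kac} gives~\eqref{mainE}. For large $t$ we also have $te_f(t)\le2\int_{t/2}^te_f$, which tends to zero.

Turning to the far field, let $\phi\in H^2(\R)$ be real and supported in $[0,T]$, and put $f_j(s,\theta)=\phi(s)h_j(-\theta)$. By~\eqref{intertw} and~\eqref{reversal},
\begin{align*}
\langle(g*\phi)(t),h_j\rangle_{\cN}=\langle\tau_tg,\check f_j\rangle
&=\langle U(t)\cW_-f,\cW_+\check f_j\rangle\\
&=\langle U(t/2)\cW_-f,\ \cT U(t/2)\cW_-f_j\rangle .
\end{align*}
Let $t\ge2T$. The first vector in the last inner product is orthogonal to $\cD_-$, and the second is orthogonal to $\cD_+$. Only their components in $\cK$ contribute, and $\cT$ commutes with $\Pi$. Squaring and summing over $j$ we find
\[
\|(g*\phi)(t)\|_{\cN}\le e_f(t/2)^{1/2}\,e_\phi^\Sigma(t/2)^{1/2}.
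\]
Lemma~\ref{lem:kac} and the Cauchy--Schwarz inequality now give
\begin{equation}\label{gphi}
\int_{4t_0}^\infty\|g*\phi\|_{\cN}\,dt+\sup_{t\ge4t_0}t\,\|(g*\phi)(t)\|_{\cN}\le C\|f\|_{3/2}\|\phi\|_{3/2}.
\end{equation}

To remove the convolution, take a real $\zeta\in C_c^\infty((-T,T))$ equal to $1$ near $0$, and let $\phi_1(s)=\frac12s^2\zeta(s)\one_{s\ge0}$. Then $\phi_1\in H^2$ and $\phi_1'''=\delta-\phi_0$ with $\phi_0\in C_c^\infty((0,T))$, so that $g=g'''*\phi_1+g*\phi_0$. Since $g'''$ is the far field of $f'''$, the bound~\eqref{gphi} proves~\eqref{maing} on $[4t_0,\infty)$. On $[0,4t_0]$ we use $\|g(t)\|_{\cN}\le C\|g\|_1\le C\|f\|_1$.
\end{proof}

\section{Sharpness of the decay rate: a dichotomy}\label{sec:sharp}

This section shows that the exponents of $t$ in Theorem~\ref{thm:main} are exact unless the resolvent is polynomially bounded. For $\omega\ge1$ let
\[
\cM(\omega)=\limsup_{\varepsilon\downarrow0}\big\|\one_{B_3}(P-\omega^2-i\varepsilon)^{-1}\one_{B_3}\big\|_{L^2\to L^2}
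\]
be the norm of the outgoing cut-off resolvent. Let $\cP$ be the Fr\'echet space of smooth pulses, with the norms $\|\cdot\|_N$, $N\in\mathbb N$.

\begin{theorem}\label{thm:dich}
Consider an obstacle or, more generally, a scatterer for which $P$ has no eigenvalues.
\begin{enumerate}
\item[(I)] If $\cM(\omega)\le C\omega^q$ for some $C$ and $q$ and all $\omega\ge1$, then for every $f\in\cP$ both $E(u,t)$ and $\|g(t)\|_{\cN}$ are $O(t^{-n})$ for every $n$.
\item[(II)] Otherwise, all $f$ in a dense $G_\delta$ subset of $\cP$ satisfy, for every $\varepsilon>0$,
\[
\limsup_{t\to\infty}t^{1+\varepsilon}E(u,t)=\limsup_{t\to\infty}t^{1+\varepsilon}\|g(t)\|_{\cN}=\infty .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Statements of type (I) are known~\cite{AB,BD,BP,CDY}; we include a short proof to cover the present generality. The new part is (II). It applies to the smooth obstacles with elliptic periodic rays of~\cite{Pop,CP}, and to the strictly convex penetrable obstacles of~\cite{PV}. For sound-soft Lipschitz obstacles the hypothesis of (I) implies the $q$-growth condition~\cite[Lem.~6.2]{CSGS}. Every such obstacle that violates the $q$-growth condition therefore falls under (II).
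\end{remark}

The proof relies on two lemmas, which adapt standard facts of the Lax--Phillips theory to our setting.

\begin{lemma}\label{lem:complete}
For every scatterer $\Ran\cW_+=\Ran\cW_-$, and every pulse satisfies
\begin{equation}\label{tail}
e_f(t)=\int_{t-R}^\infty\|g(s)\|_{\cN}^2\,ds,\qquad t\ge T .
\end{equation}
The orthogonal complement of $\Ran\cW_\pm$ is spanned by eigenvectors of $H$, and these vanish outside $B_1$. For an obstacle, $P$ and $H$ have no eigenvalues.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:boot}, for $t\ge T$ the number $e_f(t)^{1/2}$ is the distance from $\cW_-f$ to $U(-t)\cD_+=\cW_+L^2((-\infty,t-R];\cN)$. For $f\in\cP$ it tends to zero, by Lemma~\ref{lem:kac}. Translates of smooth pulses span a dense subspace of $L^2(\R;\cN)$, so $\Ran\cW_-\subset\Ran\cW_+$. The opposite inclusion follows from~\eqref{reversal}. Hence $\cW_-f=\cW_+g$, and~\eqref{tail} follows.

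The complement $\cH'$ is invariant under $U(t)$ and is contained in $\cK$, so $e_w(t)=\|w\|^2$ for $w\in\cH'$. Sum~\eqref{boot1}, with $t=2R$, over an orthonormal basis of $\one_{[0,k]}(|H|)\cH'$. By~\eqref{count} the sum is finite, so this space has finite dimension. Thus $\cH'$ is spanned by eigenvectors. The components of an eigenvector are eigenfunctions of $P$ with a positive eigenvalue. Such eigenfunctions vanish outside $B_1$, by Rellich's theorem. For an obstacle they are analytic in the connected set $\Omega^c$, and so they vanish identically.
\end{proof}

\begin{lemma}\label{lem:Wbound}
Suppose that $P$ has no eigenvalues, and that $\cM\le\Phi$ on $[1,\infty)$ for some non-decreasing function $\Phi\ge1$. Then there is a constant $C$, depending on the scatterer, such that
\[
\|W_\pm(\omega)\|^2\le C\langle\omega\rangle\,\Phi(|\omega|+1)\quad\text{for almost every }\omega\in\R .
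\]
\end{lemma}

\begin{proof}
By~\eqref{intertw} and~\eqref{Wrep}, for $y\in\cY$ and any bounded interval $I$ we have
\[
\frac1{2\pi}\int_I\|W_\pm(\omega)^*y\|^2d\omega\le\|\Lambda\one_I(H)\|^2\|y\|^2 .
\]
By Lebesgue differentiation, applied to a countable dense set of vectors $y$, it suffices to bound $|I|^{-1}\|\Lambda\one_I(H)\|^2$ for short intervals $I$.

\emph{High frequencies.} By Lemma~\ref{lem:complete} the operators $\cW_\pm$ are unitary, so the spectrum of $P$ is absolutely continuous. For $I\subset[\omega,\omega+1]$ and $\omega\ge1$, Stone's formula therefore gives $\|Q_I\|^2\le C|I|\,\omega\,\Phi(\omega+1)$. In view of~\eqref{cacc}, this proves the claim for $|\omega|\ge1$.

\emph{Low frequencies.} By~\eqref{count} the operator $\Lambda(1-iH)^{-1}$ is compact. It follows from~\eqref{boot1}, \eqref{compress} and dominated convergence that $Z(2R)(1-\cA)^{-1}$ maps weakly null sequences to null sequences, so it is compact as well. Further, $Z(t)\to0$ strongly, because $\cK\subset\Ran\cW_+$. Hence
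\[
\|Z(t)(1-\cA)^{-1}\|\to0\qquad(t\to\infty).
\]
A point $i\omega$ of the spectrum of $\cA$, with $\omega$ real, would be a boundary point of the spectrum and thus an approximate eigenvalue. This would keep the last norm at or above $\langle\omega\rangle^{-1}$ for all $t$. There is therefore no such point, and $(z-\cA)^{-1}$ is bounded on compact subsets of $\{\operatorname{Re}z\ge0\}$.

Let $I=[\omega-\varepsilon,\omega+\varepsilon]\subset[-2,2]$, $z=\varepsilon+i\omega$ and $v\in\cK$. The spectral theorem and~\eqref{compress} give
\[
\|\one_I(H)v\|^2\le2\varepsilon\operatorname{Re}\langle(z-iH)^{-1}v,v\rangle=2\varepsilon\operatorname{Re}\langle(z-\cA)^{-1}v,v\rangle\le C|I|\,\|v\|^2 .
\]
Since $\Ran\Lambda^*\subset\cK$, we conclude that $\|\Lambda\one_I(H)\|^2\le C|I|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
Both parts pass through the following property: for some $N\in\mathbb N$ and $\delta>0$,
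\begin{equation}\label{star}
\|Z(t)(1-\cA)^{-N}\|\le C(1+t)^{-\delta},\qquad t\ge0 .
\end{equation}
We will use a representation of the left-hand side. Given $v\in\cK$, the vector $(1-iH)^{-N}v$ is orthogonal to $\cD_-$. Since $\cW_-$ is unitary, this vector equals $\cW_-F$ for some $F$, and by~\eqref{intertw} and~\eqref{compress},
\begin{equation}\label{past}
\supp F\subset(-\infty,R],\qquad\|F\|_N=\|v\|,\qquad Z(t)(1-\cA)^{-N}v=\Pi U(t)\cW_-F .
\end{equation}

\emph{Step 1: consequences of~\eqref{star}.} By the semigroup property,
\begin{equation}\label{iterate}
\|Z(t)(1-\cA)^{-nN}\|\le\|Z(t/n)(1-\cA)^{-N}\|^n\le C_n(1+t)^{-n\delta}
\end{equation}
for every $n$. If $f\in\cP$, then~\eqref{intertw} and~\eqref{compress} show that
\[
\Pi U(T)\cW_-f=(1-\cA)^{-nN}\,\Pi U(T)\cW_-(1-\partial_s)^{nN}f .
\]
Hence $e_f(t)$, and with it $E(u,t)$, decays faster than any power of $t$. So does $\|g(t)\|_{\cN}$, by~\eqref{tail} for $f$ and $f'$ and the Sobolev inequality in $t$.

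Next take $n>1/\delta$ and $N'=nN$. For $\operatorname{Re}z>0$ the resolvent identity gives
\[
(z-\cA)^{-1}=\sum_{j=1}^{N'}(1-z)^{j-1}(1-\cA)^{-j}+(1-z)^{N'}\int_0^\infty e^{-zt}Z(t)(1-\cA)^{-N'}dt .
\]
By~\eqref{iterate}, $\|(z-\cA)^{-1}\|\le C(1+|z|)^{N'}$. Now let $v_1\in L^2$ be supported in $B_3$. Then $(0,v_1)\in\cK$, and by~\eqref{compress} the second component of $(z-\cA)^{-1}(0,v_1)$ coincides in $B_3$ with $z(P+z^2)^{-1}v_1$. Taking $z^2=-\omega^2-i\varepsilon$ we find that $\cM(\omega)\le C\omega^{N'}$.

Thus~\eqref{star} implies both the conclusion and the hypothesis of (I).

\emph{Step 2: proof of} (I). Lemma~\ref{lem:Wbound} gives $\|W_-(\omega)\|\le C\langle\omega\rangle^N$ for some $N$. With $F$ as in~\eqref{past}, the bounds~\eqref{boot2} and~\eqref{Planch} yield
\[
(t-2R)\|Z(t)(1-\cA)^{-N}v\|^2\le C\|F\|_N^2=C\|v\|^2 .
\]
So~\eqref{star} holds with $\delta=1/2$, and Step 1 applies.

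\emph{Step 3: proof of} (II). The sets
\[
\cP_n=\{f\in\cP:\ e_f(t)\le n(1+t)^{-1-1/n}\text{ for all }t\ge0\}
\]
are closed, convex and symmetric. Suppose that one of them has an interior point. It then contains a neighborhood of $0$, so that, for some $N$ and some $\varepsilon>0$,
\begin{equation}\label{gain}
e_f(t)\le C(1+t)^{-1-\varepsilon}\|f\|_N^2,\qquad t\ge0,
\end{equation}
for all $f\in\cP$. By mollification the same bound holds for all $f\in H^N(\R;\cN)$ with compact support in $(0,T)$.

Let $v$ and $F$ be as in~\eqref{past}, and put $s_j=R-jT/2$. Choose a smooth partition of unity formed by translates of one function and subordinate to the intervals $(s_j,s_j+T)$. It yields a decomposition
\[
F=\sum_{j\ge1}\tau_{-s_j}f_j,\qquad \supp f_j\subset(0,T),\qquad\sum_j\|f_j\|_N^2\le C\|v\|^2 .
\]
In other words, every state is the result of a train of earlier pulses. For $t\ge R$, the bound~\eqref{gain} and the Cauchy--Schwarz inequality give
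\[
\|Z(t)(1-\cA)^{-N}v\|\le\sum_{j\ge1}e_{f_j}(t-s_j)^{1/2}
\le C\Big(\sum_{j\ge1}(1+t-s_j)^{-1-\varepsilon}\Big)^{1/2}\|v\| .
\]
The right-hand side is at most $C(1+t)^{-\varepsilon/2}\|v\|$. Thus~\eqref{star} holds, and by Step 1 the function $\cM$ is polynomially bounded, contrary to hypothesis.

All the sets $\cP_n$ are therefore nowhere dense. By Baire's theorem the complement of their union is a dense $G_\delta$. For $f$ in this complement, $e_f(t)$ is not $O(t^{-1-\varepsilon})$ for any $\varepsilon>0$. The same is then true of $E(u,t)$, by~\eqref{boot1}, and of $\|g(t)\|_{\cN}$, by~\eqref{tail}.
\end{proof}

\section{Decay for plane waves and for sources at a finite distance}\label{sec:other}

Two important kinds of incident field are not of the form~\eqref{bdef} with $f$ a pulse: single plane waves, which have infinite energy, and fields emitted near the scatterer. This section treats both by approximation, one frequency at a time.

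Let $\chi\in C_c^\infty(B_2)$ equal $1$ near $\overline{B_1}$. For an obstacle it is enough that $\chi=1$ near $\Omega$. Let $b$ solve the free wave equation near $\supp\chi$ at all times. Suppose that $b$ vanishes there for large negative $t$, and that it vanishes in $B_R$ for $t\ge t_1$, where $t_1\ge0$. The corresponding total field is
\begin{equation}\label{total}
u=(1-\chi)b+v,\qquad v_{tt}+Pv=G:=-[\Delta,\chi]b,\qquad v=0\ \text{ for }t\ll0 .
\end{equation}
In all the cases below $G\in L^1(\R;L^2)$. By uniqueness, \eqref{total} agrees with the earlier definition when $b$ comes from a pulse.

\begin{theorem}[Plane waves]\label{thm:plane}
Let $\phi\in H^1(\R)$ be supported in $[0,T]$, and let $u_\theta$ be the total field for $b=\phi(t-x\cdot\theta)$. For every scatterer and all $t\ge2t_0$,
\begin{align}
\int_{S^2}E(u_\theta,t)\,d\theta&\le C\,t^{-1}\|\phi\|_\sigma^2,\label{avg}\\
\sup_{\theta\in S^2}E(u_\theta,t)&\le C\,t^{-1}(\log t)^2\|\phi\|_6^2,\label{every}
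\end{align}
where the constant in~\eqref{every} is uniform. For a smooth obstacle \eqref{every} also holds without the logarithm, with a constant depending on $\Omega$.
\end{theorem}

\begin{remark}
For a smooth obstacle $\sigma=1$, and $\|\phi\|_1^2$ is comparable to the incident energy per unit area. In this case~\eqref{avg} involves \emph{no loss of derivatives}. The uniform decay that trapping forbids for individual waves~\cite{Ral} is thus restored by averaging over the direction of incidence.
\end{remark}

\begin{theorem}[Sources outside the convex hull]\label{thm:near}
Let $\Omega$ be a smooth obstacle, and let $\Sigma$ be a compact set disjoint from its convex hull. There exist $\vartheta\in(0,1]$ and $C$ such that every solution with smooth initial data $(u_0,u_1)$ supported in $\Sigma$ satisfies
\[
E(u,t)\le C(1+t)^{-\vartheta}\|(u_0,u_1)\|_{H^9\times H^8}^2,\qquad t\ge0 .
\]
There is a radius $\rho_0=\rho_0(\Omega)$ such that one may take $\vartheta=1$ whenever $\Sigma\cap\overline{B_{\rho_0}}=\emptyset$.
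\end{theorem}

The proofs use the following lemma, in which
\[
\cE_\omega h(x)=c_0\int_{S^2}e^{-i\omega x\cdot\theta}h(\theta)\,d\theta,\qquad h\in\cN,
\]
denotes a Herglotz wave, $\hat b$ is the Fourier transform of $b$ in time, and $W(\omega)=\|W_+(\omega)\|$.

\begin{lemma}\label{lem:general}
For $b$ and $u$ as in~\eqref{total} there is a function $g_b\in L^2(\R;\cN)$ with the following properties. For almost every $\omega$ and all $h\in\cN$,
\begin{equation}\label{gb}
\|\hat g_b(\omega)\|\le2\|h\|+W(\omega)\big\|[\Delta,\chi]\big(\hat b(\omega)-\cE_\omega h\big)\big\|_{L^2}.
\end{equation}
For every measurable set $X\subset\R$ and all $t\ge2(t_1+2R)$, with a uniform constant,
\begin{equation}\label{split}
E(u,t)\le\frac Ct\int_{\R\setminus X}W^2\|\hat g_b\|^2d\omega+C\Big(\int_XW\|\hat g_b\|\,d\omega\Big)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $w_b=\int U(-s)(0,G(s))\,ds$ and $g_b=\cW_+^*w_b$. For $t\ge t_1$ we have $(v,v_t)=U(t)w_b$, and $u=v$ in $B_R$. The vectors $(0,G(s))$ lie in $\cK$, so $U(t_1)w_b\perp\cD_-$. They also lie in $\Ran\cW_+$, by Lemma~\ref{lem:complete}: either $G$ is supported outside $B_1$, or there are no eigenvectors. Hence $w_b=\cW_+g_b$, and~\eqref{boot2} gives
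\[
E(u,t)\le\frac Ct\int_{t_1}^t\|\Lambda U(s)\cW_+g_b\|^2ds .
\]
Write $g_b=\one_{\R\setminus X}(D)g_b+\one_X(D)g_b$. Applying the first bound in~\eqref{Planch} to the first term and the second bound to the second term, we obtain~\eqref{split}.

Next, pair $w_b$ with $\cW_+F$, where $\hat F$ has compact support, and use~\eqref{Wrep}. This gives
\begin{equation}\label{gform}
\hat g_b(\omega)=-W_+(\omega)^*\big(0,[\Delta,\chi]\hat b(\omega)\big)\quad\text{for almost every }\omega .
\end{equation}
Consider in particular the field~\eqref{bdef} with $f=\phi\otimes h$, where $0\ne\phi\in C_c^\infty((0,T))$. Then $\hat b=\hat\phi\,\cE_\omega h$. For large $t$ we have $v=u-b$, so $w_b=\cW_-f-\cW_+f$ and $g_b=\cW_+^*\cW_-f-f$. The contraction $\cW_+^*\cW_-$ commutes with every $\one_I(D)$. It follows that $\|\hat g_b(\omega)\|\le2|\hat\phi(\omega)|\,\|h\|$ almost everywhere.

The zeros of $\hat\phi$ are isolated, and $h$ may run through a countable dense set. Hence, for almost every $\omega$,
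\[
\big\|W_+(\omega)^*\big(0,[\Delta,\chi]\cE_\omega h\big)\big\|\le2\|h\|\quad\text{for all }h\in\cN .
\]
Combining this with~\eqref{gform} for a general field $b$ proves~\eqref{gb}.
\end{proof}

For a smooth obstacle, Burq's theorem~\cite[Thm.~2]{Burq98} states that $\cM(\omega)\le Ce^{C\omega}$ for $\omega\ge1$. By Lemma~\ref{lem:Wbound} there is then a constant $\alpha=\alpha(\Omega)>0$ such that
\begin{equation}\label{burq}
W(\omega)\le Ce^{\alpha|\omega|}\quad\text{for almost every }\omega\in\R .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
By linearity, the total field of the pulse $\phi\otimes h$ is $c_0\int h(\theta)u_\theta\,d\theta$. Parseval's identity on $S^2$ therefore gives $c_0^2\int E(u_\theta,t)\,d\theta\le e_\phi^\Sigma(t)$, and~\eqref{avg} follows from Lemma~\ref{lem:kac}.

Now fix $\theta$, so that $\hat b=\hat\phi(\omega)e^{-i\omega x\cdot\theta}$ and $t_1=T+R$. In~\eqref{gb} we use $\hat\phi(\omega)$ times the density of Lemma~\ref{lem:approx}(a), with $L=\lceil41\langle\omega\rangle+\log(2+W(\omega))\rceil$. The result is
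\[
\|\hat g_b(\omega)\|\le C\langle\omega\rangle|\hat\phi(\omega)|\log(2+W(\omega))\le C\langle\omega\rangle^{-5}\log(2+W(\omega))\,\|\phi\|_6 .
\]
Take $X=\{W>t\}$ in~\eqref{split}. Off $X$ we have $\log(2+W)\le\log(2+t)$, and on $X$ we have $\log(2+W)\le Wt^{-1}\log(2+t)$. Since $\int\langle\omega\rangle^{-5}W^2d\omega\le C$ by~\eqref{WL2}, the bound~\eqref{every} follows. For a smooth obstacle, \eqref{burq} gives $\log(2+W)\le C\langle\omega\rangle$, and we take $X=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
Each point of $\Sigma$ is strictly separated from $\Omega$ by a plane, and so it lies outside some closed ball whose interior contains $\Omega$. We split the data by a finite partition of unity. For each piece we translate and rescale, enlarging $R$ as needed. In this way we may assume that $\Omega\subset B_1$ and that the data are supported outside $\overline{B_\rho}$, for some $\rho>1$. We normalize their norm in $H^9\times H^8$ to $1$.

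Let $b$ be the free solution with these data for $t>0$, extended by zero to $t<0$. Choose $\chi\in C_c^\infty(B_1)$ equal to $1$ near $\Omega$. Then $u$ is given by~\eqref{total} for $t>0$. Near $\overline{B_\rho}$ the field $b$ is a smooth solution at all times, and by Huygens' principle it vanishes in $B_\rho\cup B_R$ for large $t$. The Sobolev embedding bounds its derivatives of order at most $7$, so
\[
\|\hat b(\omega)\|_{C^1(\overline{B_\rho})}\le C\langle\omega\rangle^{-6}.
\]

For $|\omega|\ge1$ we use in~\eqref{gb} the density given by Lemma~\ref{lem:approx}(b). The difference $\hat b-\cE_\omega h$ solves the Helmholtz equation in $B_1$, so its $H^1$ norm on $\supp\chi$ is at most $C|\omega|$ times its $L^2(B_1)$ norm. For $|\omega|<1$ we take $h=0$. In both cases
\[
\|\hat g_b(\omega)\|\le C\langle\omega\rangle^{-5}\big(1+e^{-\kappa(\rho)|\omega|}W(\omega)\big).
\]
Set $\vartheta=\min(1,\kappa(\rho)/\alpha)$. By~\eqref{burq} we have $e^{-\kappa|\omega|}W^\vartheta\le C$, and therefore
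\[
W\|\hat g_b\|\le C\langle\omega\rangle^{-5}(1+W)^{2-\vartheta}.
\]
Take $X=\{1+W>t^{1/2}\}$ in~\eqref{split}. Then
\[
(1+W)^{4-2\vartheta}\le t^{1-\vartheta}(1+W)^2\ \text{ off }X,\qquad(1+W)^{2-\vartheta}\le t^{-\vartheta/2}(1+W)^2\ \text{ on }X .
\]
By~\eqref{WL2}, both terms in~\eqref{split} are $O(t^{-\vartheta})$. Bounded times are covered by conservation of energy.

Finally, since $\kappa(\rho)\to\infty$, we may choose $\rho_0$ with $\kappa(\rho_0)\ge\alpha$. Data supported outside $\overline{B_{\rho_0}}$ require no change of coordinates, and for them $\vartheta=1$.
\end{proof}

\appendix
\section{Approximation by Herglotz waves}

Part (b) of the following lemma splits the spherical harmonics at the turning point of the Bessel equation, as in John's study of stable continuation~\cite{John}.

\begin{lemma}\label{lem:approx}
\textup{(a)} Let $\theta_0\in S^2$ and $\omega\in\R$, and let $L\ge41\langle\omega\rangle$ be an integer. There exists $h\in\cN$ such that, with an absolute constant,
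\[
\|h\|\le CL,\qquad\|e^{-i\omega x\cdot\theta_0}-\cE_\omega h\|_{C^1(\overline{B_2})}\le Ce^{-L}.
\]

\textup{(b)} Let $\rho>1$ and $\kappa(\rho)=(\rho^{2/3}-1)^{1/2}(\rho^{1/3}-1)$. Let $|\omega|\ge1$, let $v$ solve $\Delta v+\omega^2v=0$ near $\overline{B_\rho}$, and put $M=\|v\|_{C^1(\overline{B_\rho})}$. There exists $h\in\cN$ such that
\[
\|h\|\le C(\rho)|\omega|M,\qquad\|v-\cE_\omega h\|_{L^2(B_1)}\le C(\rho)e^{-\kappa(\rho)|\omega|}M .
\]
\end{lemma}

\begin{proof}
(a) Let $K_L$ be the reproducing kernel at $\theta_0$ for the spherical harmonics of degree at most $L$, and let $h=K_L/c_0$. Then $\|K_L\|=(L+1)/\sqrt{4\pi}$. The functional $\varphi\mapsto\varphi(\theta_0)-\int\varphi K_L\,d\theta$ has norm at most $L+2$ on $C(S^2)$, and it annihilates polynomials of degree at most $L$.

For $|x|\le2$, Taylor's formula approximates $e^{-i\omega x\cdot\theta}$ by a polynomial in $\theta$ of degree at most $L-1$, with error at most
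\[
(2|\omega|)^L/L!\le(2e|\omega|/L)^L\le e^{-2L}.
\]
Apply the functional to $e^{-i\omega x\cdot\theta}$ and to its $x$-gradient $-i\omega\theta e^{-i\omega x\cdot\theta}$. The $C^1$ norm in the statement is then at most $C(L+2)\langle\omega\rangle e^{-2L}\le Ce^{-L}$.

(b) Replacing $h(\theta)$ by $h(-\theta)$ if necessary, we may assume that $\omega\ge1$. Expand $v(r\theta)=\sum_\ell j_\ell(\omega r)Y_\ell(\theta)$, where $j_\ell$ is the spherical Bessel function and $Y_\ell$ is a spherical harmonic of degree $\ell$. The function $y_\ell(s)=sj_\ell(s)$ satisfies
\[
y_\ell''+p\,y_\ell=0,\qquad p(s)=1-\nu^2/s^2,\qquad\nu=\sqrt{\ell(\ell+1)} .
\]
Parseval's identity for $\omega rv$ and $\partial_r(rv)$ gives
\begin{equation}\label{pars}
\sum_\ell\big(y_\ell(\omega r)^2+y_\ell'(\omega r)^2\big)\|Y_\ell\|^2\le C\omega^2M^2,\qquad0<r\le\rho .
\end{equation}
Call $\ell$ \emph{low} if $\nu\le\rho^{2/3}\omega$, and \emph{high} otherwise. Define $h=(4\pi c_0)^{-1}\sum_{\ell\text{ low}}i^\ell Y_\ell$. By the Funk--Hecke formula, $\cE_\omega h$ is the sum of the low terms in the expansion of $v$.

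For $s>\nu$ the function $y_\ell^2+(y_\ell')^2/p$ has derivative $-p'(y_\ell')^2/p^2\le0$, and it tends to $1$ as $s\to\infty$. Since $0<p\le1$ there, it follows that $y_\ell^2+(y_\ell')^2\ge p$. For low $\ell$ we have $p(\rho\omega)\ge1-\rho^{-2/3}$, and so~\eqref{pars} with $r=\rho$ yields $\|h\|\le C\omega M$.

Now let $\ell$ be high. The function $y_\ell$ is positive and increasing near $0$, and it remains so on $(0,\nu]$, where $p\le0$. On $[\omega,\rho^{1/3}\omega]$ we have $y_\ell''\ge(\rho^{2/3}-1)y_\ell$. By comparison,
\[
y_\ell(\rho^{1/3}\omega)\ge\cosh(\kappa\omega)\,y_\ell(\omega)\ge\cosh(\kappa\omega)\,y_\ell(\omega r)\ge0,\qquad0<r\le1 .
\]
Using~\eqref{pars} with $r=\rho^{1/3}$ we conclude that
\[
\|v-\cE_\omega h\|_{L^2(B_1)}^2=\omega^{-2}\sum_{\ell\text{ high}}\|Y_\ell\|^2\int_0^1y_\ell(\omega r)^2dr\le Ce^{-2\kappa\omega}M^2 .\qedhere
\]
\end{proof}

\end{document}
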